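# Bernoulli crossed products of groups with positive first $L^2$-Betti number

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Lambda$ be any countable group with positive first $L^2$-Betti number. We prove that the Bernoulli crossed products $(P,\phi)^\Lambda\rtimes\Lambda$, where $P$ is a nontrivial amenable factor and $\phi$ is almost periodic, are completely classified by Connes's Sd-invariant. The same invariant classifies the actions up to cocycle conjugacy. This was known for groups with an infinite amenable free factor. It now also holds for surface groups, for free products of property (T) groups and for certain torsion groups. We deduce it from an absorption theorem that is valid for arbitrary base algebras. For the linear analogue of that theorem, positivity of the first $L^2$-Betti number is also necessary among nonamenable groups.

## 1 Introduction

Popa's deformation/rigidity theory provides many ways to show that two crossed products by nonamenable groups are different. There are far fewer ways to show that two of them are the same. For Bernoulli actions, the basic result of this kind is due to Bowen [Bo11]: all nontrivial Bernoulli shifts of a free group $\mathbb F_n$ are orbit equivalent, although entropy distinguishes them up to conjugacy [Bo10]. The isomorphism is first produced for an amenable free factor and then co-induced to the whole group.

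This article concerns the noncommutative Bernoulli actions that Connes [Co74] used to construct full factors of type III. A von Neumann algebra $P$ with a normal faithful state $\phi$ gives rise to the shift action $\Lambda\curvearrowright(P,\phi)^\Lambda$ on the infinite tensor product. We write $\Gamma(P,\phi)$ for the multiplicative group generated by the eigenvalues of the modular operator $\Delta_\phi$.

For amenable factors $P$ with almost periodic states, Vaes and Verraedt [VV15] found two opposite phenomena. If $\Lambda=\Sigma*\Upsilon$ with $\Sigma$ infinite amenable and $\Upsilon$ nontrivial, the crossed product remembers nothing about the base except $\Gamma(P,\phi)$. If $\Lambda$ is, for instance, a direct product of two nonabelian free groups, it remembers the action up to conjugacy. One is led to ask which property of $\Lambda$ makes the base disappear. The isomorphism theorem of [VV15] combines Ocneanu's theorem [Oc85] with Bowen's co-induction. It therefore does not apply to a surface group, nor to $\mathrm{SL}_3(\mathbb Z)*\mathrm{SL}_3(\mathbb Z)$.

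Peterson and Sinclair [PS12] showed that the condition $\beta_1^{(2)}(\Lambda)>0$ obstructs cocycle superrigidity for Bernoulli shifts. Our first main result says that, for noncommutative Bernoulli actions, this condition already forces the base to disappear.

**Theorem A.** *Let $\Lambda$ be a countable group with $\beta_1^{(2)}(\Lambda)>0$. For $i=0,1$, let $P_i$ be a nontrivial amenable factor with a normal faithful almost periodic state $\phi_i$. The following statements are equivalent.*

1. *$\Gamma(P_0,\phi_0)=\Gamma(P_1,\phi_1)$.*
2. *The actions $\Lambda\curvearrowright(P_i,\phi_i)^\Lambda$ are cocycle conjugate through a state preserving isomorphism.*
3. *The factors $(P_i,\phi_i)^\Lambda\rtimes\Lambda$ are isomorphic.*

*When $\Lambda$ also varies, over the icc groups with $\beta_1^{(2)}(\Lambda)>0$ in the class $\mathcal C$ of [VV15, Definition 4.2], the group $\Gamma(P,\phi)$ and the isomorphism class of $\Lambda$ form a complete isomorphism invariant of $(P,\phi)^\Lambda\rtimes\Lambda$.*

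Already the tracial case is new. It says that
$$M_2(\mathbb C)^\Lambda\rtimes\Lambda\;\cong\;M_3(\mathbb C)^\Lambda\rtimes\Lambda\;\cong\;R^\Lambda\rtimes\Lambda ,$$
where $R$ is the hyperfinite II$_1$ factor.

The hypothesis on $\Lambda$ holds for surface groups of genus at least two, for free products $\Lambda_1*\Lambda_2$ with $|\Lambda_1|\ge2$ and $|\Lambda_2|\ge3$, and for finitely presented groups of deficiency at least two. It also holds for certain torsion groups [Os09] and simple groups [OT13]. By [PV14, Io15] and [VV15, Remark 4.3], the class $\mathcal C$ contains all these free products and all weakly amenable groups with $\beta_1^{(2)}>0$. So Theorem A contains [VV15, Theorem A]. The new part of Theorem A is the construction of isomorphisms. The results that distinguish the factors are taken from [Co74, VV15].

Restricting to centralizers shows that two Connes–Størmer Bernoulli shifts of $\Lambda$ with the same ratio group are cocycle conjugate, whatever their entropies. For comparison, Nicoara and Popa [NP26] recently classified the Connes–Størmer shifts of $\mathbb Z$ up to conjugacy by their entropy.

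Theorem A follows from a result in which the base need not be amenable, need not be a factor, and need not have an almost periodic state. Denote by $P_{\rm ap}\subset P$ the von Neumann algebra generated by the eigenoperators of the modular group. For a countable subgroup $\Gamma\subset\mathbb R_0^+$, let $(R_\Gamma,\omega_\Gamma)$ be the Araki–Woods factor with modular point spectrum $\Gamma$ defined in Section 2.3. For trivial $\Gamma$, this is $R$ with its trace.

**Theorem B.** *Let $\Lambda$ be a countable group with $\beta_1^{(2)}(\Lambda)>0$. Let $P$ be any von Neumann algebra with separable predual and a normal faithful state $\phi$, and put $\Gamma=\Gamma(P,\phi)$. The Bernoulli actions of $\Lambda$ with bases*
$$(P,\phi)\qquad\text{and}\qquad(P\mathbin{\overline\otimes}R_\Gamma,\ \phi\otimes\omega_\Gamma)$$
*are cocycle conjugate through a state preserving isomorphism if and only if $P_{\rm ap}$ is nonabelian.*

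For an arbitrary II$_1$ factor $P$, the crossed product $P^\Lambda\rtimes\Lambda$ thus depends only on $P\mathbin{\overline\otimes}R$. In particular, it does not change when $P$ is amplified. Likewise, $L(H\wr\Lambda)\cong L((H\times S_\infty)\wr\Lambda)$ for every nonabelian countable group $H$, where $S_\infty$ is the group of finitely supported permutations of $\mathbb N$. The opposite extreme $P_{\rm ap}=\mathbb C1$ was studied by Verraedt [Ve15], who proved rigidity results in that case.

For amenable bases with a center, Theorem B shows that exactly the classical part of the action survives.

**Theorem C.** *Let $\Lambda$ be a countable group with $\beta_1^{(2)}(\Lambda)>0$. For $i=0,1$, let $P_i$ be a nonabelian amenable von Neumann algebra with a normal faithful almost periodic state $\phi_i$. The actions $\Lambda\curvearrowright(P_i,\phi_i)^\Lambda$ are cocycle conjugate through a state preserving isomorphism if and only if $\Gamma(P_0,\phi_0)=\Gamma(P_1,\phi_1)$ and the classical Bernoulli shifts $\Lambda\curvearrowright(\mathcal Z(P_i),\phi_i)^\Lambda$ are conjugate.*

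When $\Lambda$ is sofic, the last condition means that the two centers have the same Shannon entropy [Bo10, KL11, Se22].

We do not prove that, for nonamenable groups, the hypothesis $\beta_1^{(2)}(\Lambda)>0$ is necessary in Theorem A. It is necessary in the linear version of the problem, where direct sums replace tensor products and Hilbert–Schmidt perturbations replace cocycles. Write $\lambda^{(k)}$ for the direct sum of $k\in\{1,2,\dots,\infty\}$ copies of the left regular representation.

**Theorem D.** *Let $\Lambda$ be a nonamenable countable group and let $k\ne l$. There is a unitary $U$ such that $U\lambda^{(k)}_gU^*-\lambda^{(l)}_g$ is Hilbert–Schmidt for all $g\in\Lambda$ if and only if $\beta_1^{(2)}(\Lambda)>0$.*

The proof of Theorem B makes no use of amenable subgroups of $\Lambda$. We add a copy of $M_2(\mathbb C)$ to the base and show that it can be hidden inside $P^\Lambda$. First we translate the added copies from the right, which commutes with the Bernoulli action. Then, at every site $x\in\Lambda$, we perform a fraction $f(x)\in[0,1]$ of a flip between the added copy and a matrix algebra in $P$. If $f$ is invariant under left translations up to $\ell^2(\Lambda)$, this operation commutes with the action up to a $1$-cocycle. Positivity of $\beta_1^{(2)}(\Lambda)$ provides functions $f$ that vanish near the identity, equal $1$ on a distant translate of that neighborhood, and give an arbitrarily small cocycle. A limit of such operations is the required isomorphism.

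Several ingredients have predecessors. Connecting the flip to the identity is Popa's malleability [Po06]. Performing an exchange slowly along the index set goes back to Berg's work on weighted shifts [Be75]. Our cocycles are analogues of those in [PS12], and almost invariant functions on $\Lambda$ were used in [VW18] to construct nonsingular Bernoulli actions. The passage to the limit is a one-sided approximate intertwining in the sense of Elliott, see [Rø02, Proposition 2.3.5].

Section 3 constructs the functions $f$ and the associated automorphisms. Section 4 proves the absorption theorem, and Section 5 deduces Theorems A, B and C. Theorem D is proved in the appendix.

## 2 Preliminaries and notations

Throughout, von Neumann algebras have separable predual and states are normal and faithful. We write $\|a\|_\phi=\phi(a^*a)^{1/2}$, and distances are taken in this norm.

### 2.1 Spectral subspaces

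For $\gamma>0$, put
$$P_{\phi,\gamma}=\{a\in P\mid\sigma^\phi_t(a)=\gamma^{it}a\text{ for all }t\in\mathbb R\}.$$
This space is nonzero exactly when $\gamma$ is an eigenvalue of $\Delta_\phi$. If $a\in P_{\phi,\gamma}$, then the polar part of $a$ lies in $P_{\phi,\gamma}$ and $\phi(aa^*)=\gamma\,\phi(a^*a)$. The centralizer is $P_\phi=P_{\phi,1}$. The spaces $P_{\phi,\gamma}$ generate $P_{\rm ap}$, and $\phi$ is almost periodic if and only if $P_{\rm ap}=P$.

We call $\gamma$ *admissible* for $(P,\phi)$ if $P_{\phi,\gamma}$ contains a nonzero partial isometry $v$ with $v^2=0$.

**Lemma 2.1.** *Every eigenvalue $\gamma\ne1$ of $\Delta_\phi$ is admissible, and $1$ is admissible if $P_\phi$ is nonabelian. Consequently, the set of admissible numbers is nonempty if and only if $P_{\rm ap}$ is nonabelian, and it then generates $\Gamma(P,\phi)$.*

*Proof.* In both cases there is an $a\in P_{\phi,\gamma}$ that does not commute with $P_\phi$. This is clear for $\gamma=1$. For $\gamma\neq1$, take any nonzero partial isometry $a\in P_{\phi,\gamma}$. If $a$ commuted with $a^*a$ and $aa^*$, which lie in $P_\phi$, we would get $aa^*\le a^*a$ and $a^*a\le aa^*$. This contradicts $\phi(aa^*)=\gamma\,\phi(a^*a)$.

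So there is a projection $q\in P_\phi$ with $(1-q)aq\ne0$. The polar part of $(1-q)aq$ is the required $v$.

Such a $v$ does not commute with $v^*$, so $P_{\rm ap}$ is nonabelian whenever an admissible number exists. If none exists, then $1$ is the only eigenvalue and $P_{\rm ap}=P_\phi$ is abelian. ∎

### 2.2 Bernoulli actions and cocycle conjugacy

For $a\in P$ and $x\in\Lambda$, we denote by $a_x\in P^\Lambda$ the copy of $a$ in position $x$. For $F\subset\Lambda$, we view $P^F\subset P^\Lambda$. The Bernoulli action is given by $\alpha_g(a_x)=a_{gx}$, and we use the letter $\alpha$ for every base. The canonical unitaries of a crossed product are denoted by $u_g$.

Let $\Lambda\curvearrowright^\alpha(M,\varphi)$ and $\Lambda\curvearrowright^\beta(N,\psi)$ be state preserving actions. We write $M\sim N$ if they are cocycle conjugate through a state preserving isomorphism. This means that there are a state preserving isomorphism $\Psi:M\to N$ and unitaries $v_g\in N_\psi$ such that
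$$v_{gh}=v_g\,\beta_g(v_h),\qquad\Psi\circ\alpha_g=\operatorname{Ad}v_g\circ\beta_g\circ\Psi\qquad(g,h\in\Lambda).$$
This is an equivalence relation. The map $\Psi$ extends to an isomorphism of the crossed products by $u_g\mapsto v_gu_g$.

### 2.3 The model factors

Let $\omega_\gamma$ be the state on $M_2(\mathbb C)$ with density $(1+\gamma)^{-1}\operatorname{diag}(\gamma,1)$. The matrix unit $e_{12}$ then lies in the spectral subspace of $\gamma$. For a nonempty countable set $S\subset\mathbb R_0^+$, put
$$(R_S,\omega_S)=\Big(\overline{\bigotimes_{\gamma\in S}}\,(M_2(\mathbb C),\omega_\gamma)\Big)^{\mathbb Z}.$$
The state $\omega_S$ is almost periodic, and its modular point spectrum is the group generated by $S$.

We use two results from [VV15].

* **[VV15, Lemma 2.4].** If $(M,\varphi)$ is an infinite tensor power of a factor with an almost periodic state, then $M_\varphi'\cap M=\mathbb C1$.
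* **[VV15, Theorem 3.1], for the group $\mathbb Z$.** Let $(M_i,\varphi_i)$, $i=0,1$, be nontrivial amenable factors with almost periodic states, factorial centralizers and the same modular point spectrum. Suppose that each carries a state preserving action of $\mathbb Z$ that is outer on the centralizer. Then these actions are cocycle conjugate through a state preserving isomorphism. In particular, $(M_0,\varphi_0)\cong(M_1,\varphi_1)$.

**Lemma 2.2.** *Let $\Gamma$ be the group generated by $S$. If $P$ is amenable, $\phi$ is almost periodic and $\Gamma(P,\phi)\subset\Gamma$, there is a state preserving isomorphism*
$$(P\mathbin{\overline\otimes}R_S,\ \phi\otimes\omega_S)\cong(\mathcal Z(P)\mathbin{\overline\otimes}R_\Gamma,\ \phi\otimes\omega_\Gamma).$$
*In particular, $(R_S,\omega_S)\cong(R_\Gamma,\omega_\Gamma)$.*

*Proof.* First let $P$ be a factor, possibly $\mathbb C$. Put $(M,\varphi)=(P\mathbin{\overline\otimes}R_S,\phi\otimes\omega_S)$. The state $\varphi$ is almost periodic with point spectrum $\Gamma$.

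Let $z\in\mathcal Z(M_\varphi)$. Since $z$ commutes with $1\otimes(R_S)_{\omega_S}$, the first quoted result gives $z=z_0\otimes1$. For $a\in P_{\phi,\gamma}\setminus\{0\}$, choose a nonzero $b\in(R_S)_{\omega_S,\gamma^{-1}}$. Then $a\otimes b\in M_\varphi$, so $z_0$ commutes with $a$. Hence $z_0$ is scalar and $M_\varphi$ is a factor.

Let $\mathbb Z$ act on $M$ by the identity on $P$ and the shift on $R_S$. Choose a nonzero element with state zero in the centralizer of $\overline{\bigotimes}_{\gamma\in S}(M_2(\mathbb C),\omega_\gamma)$. Its copies in the positions $n\to\infty$ form a central sequence in $M_\varphi$ that no nontrivial power of the shift asymptotically fixes. So the action is outer on $M_\varphi$. All of this also applies to $R_\Gamma$, and the second quoted result gives $(M,\varphi)\cong(R_\Gamma,\omega_\Gamma)$.

In general, write $(P,\phi)=\int^\oplus_Z(P_z,\phi_z)\,d\mu(z)$ with $\mathcal Z(P)=L^\infty(Z,\mu)$. The modular group decomposes accordingly. Decomposing a countable generating family of eigenoperators shows that, for almost every $z$, the state $\phi_z$ on the amenable factor $P_z$ is almost periodic with $\Gamma(P_z,\phi_z)\subset\Gamma$. Thus $(P_z\mathbin{\overline\otimes}R_S,\phi_z\otimes\omega_S)\cong(R_\Gamma,\omega_\Gamma)$ for almost every $z$.

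Identify the GNS spaces measurably with one Hilbert space. The pairs $(z,U)$, where $U$ is a unitary carrying $P_z\mathbin{\overline\otimes}R_S$ onto $R_\Gamma$ and the first GNS vector to the second, form a Borel set. The Jankov–von Neumann selection theorem gives a measurable choice $z\mapsto U_z$. The direct integral of the $U_z$ implements the required isomorphism. ∎

## 3 Dirichlet functions and gradual automorphisms

For $f:\Lambda\to\mathbb R$, write $(g\cdot f)(x)=f(g^{-1}x)$. We call $f$ a *Dirichlet function* if $g\cdot f-f\in\ell^2(\Lambda)$ for all $g\in\Lambda$.

By [BV97] and [PT11, Corollary 2.4], we have $\beta_1^{(2)}(\Lambda)>0$ if and only if $\Lambda$ is nonamenable and $H^1(\Lambda,\ell^2(\Lambda))\neq0$. Every real $1$-cocycle $b:\Lambda\to\ell^2(\Lambda)$ has the form $b(g)=g\cdot\xi-\xi$, with $\xi(x)=b(x^{-1})(e)$. So when $\beta_1^{(2)}(\Lambda)>0$, there is a Dirichlet function outside $\ell^2(\Lambda)+\mathbb R1$.

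Nonamenability gives a finite set $K_0\subset\Lambda$ and a constant $\kappa$ such that
$$\|\xi\|_2^2\le\kappa\sum_{g\in K_0}\|g\cdot\xi-\xi\|_2^2\qquad\text{for all }\xi\in\ell^2(\Lambda).\tag{3.1}$$

The Betti number enters the construction only through the next lemma.

**Lemma 3.1.** *Assume that $\beta_1^{(2)}(\Lambda)>0$. For all finite subsets $F,K\subset\Lambda$ and $\varepsilon>0$, there exist $h\in\Lambda$ and a Dirichlet function $f:\Lambda\to[0,1]$ such that*
$$f|_F=0,\qquad f|_{Fh}=1,\qquad\|g\cdot f-f\|_2\le\varepsilon\ \text{ for all }g\in K.$$

*Proof.* Fix a Dirichlet function $\xi_0\notin\ell^2(\Lambda)+\mathbb R1$. Choose numbers $c_g>0$ with $\sum_gc_g\|g\cdot\xi_0-\xi_0\|_2^2<\infty$. Let $\mathcal D$ be the real Hilbert space of functions $\xi:\Lambda\to\mathbb R$, modulo constants, for which
$$\|\xi\|_{\mathcal D}^2=\sum_{g\in\Lambda}c_g\,\|g\cdot\xi-\xi\|_2^2<\infty.$$
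For all $x,y\in\Lambda$, we have
$$|\xi(xy)-\xi(y)|\le c_{x^{-1}}^{-1/2}\,\|\xi\|_{\mathcal D}.\tag{3.2}$$
So there are vectors $r(h)\in\mathcal D$ with $\langle\xi,r(h)\rangle=\xi(h)-\xi(e)$ for all $\xi\in\mathcal D$.

The right translations $(\rho_k\xi)(x)=\xi(xk)$ define an orthogonal representation on $\mathcal D$. The map $\xi\mapsto(c_g^{1/2}(g\cdot\xi-\xi))_g$ embeds it in a multiple of the right regular representation. Its coefficients therefore vanish at infinity. Since $\xi(hk)-\xi(k)=\langle\rho_k\xi,r(h)\rangle$, we have
$$r(hk)=r(k)+\rho_k^{-1}r(h).$$

We claim that $r$ is unbounded. Suppose it is bounded. The isometries $\eta\mapsto r(k)+\rho_k^{-1}\eta$ map $r(\Lambda)$ onto itself, so they fix its circumcenter $\eta$. Then $r(k)=\eta-\rho_k^{-1}\eta$ and
$$\xi_0(k)-\xi_0(e)=\langle\xi_0,\eta\rangle-\langle\rho_k\xi_0,\eta\rangle .$$
After subtracting a constant, $\xi_0$ thus vanishes at infinity. For $t>0$, the function $\xi_t=\operatorname{sign}(\xi_0)\max(|\xi_0|-t,0)$ is finitely supported and satisfies $|g\cdot\xi_t-\xi_t|\le|g\cdot\xi_0-\xi_0|$ pointwise. By (3.1), the norms $\|\xi_t\|_2$ are bounded. Letting $t\to0$ gives $\xi_0\in\ell^2(\Lambda)$. This contradiction proves the claim.

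Take $C\ge c_{x^{-1}}^{-1/2}$ for all $x\in F$. Choose $h$ with $L=\|r(h)\|_{\mathcal D}>2C$, and represent the unit vector $r(h)/L$ by a function $\xi$ with $\xi(e)=0$. Then $\xi(h)=L$. By (3.2), we have $\xi\le C$ on $F$ and $\xi\ge L-C$ on $Fh$. The function
$$f=\min\Big(1,\ \max\Big(0,\ \frac{\xi-C}{L-2C}\Big)\Big)$$
equals $0$ on $F$ and $1$ on $Fh$. It satisfies $\|g\cdot f-f\|_2\le c_g^{-1/2}/(L-2C)$ for every $g\in\Lambda$. By the claim, $L$ can be taken arbitrarily large. ∎

Now let $(Q,\psi)$ be a von Neumann algebra with a state. Write $\varphi$ for the product state on $Q^\Lambda$ and for its canonical extension to $Q^\Lambda\rtimes\Lambda$. Let $\mathcal G$ be the group of state preserving automorphisms $\Theta$ of $Q^\Lambda\rtimes\Lambda$ such that
$$\Theta(Q^\Lambda)=Q^\Lambda\qquad\text{and}\qquad\Theta(u_g)u_g^*\in Q^\Lambda\ \text{ for all }g\in\Lambda.$$
Every $\Theta\in\mathcal G$ commutes with the modular group. So $g\mapsto\Theta(u_g)u_g^*$ is a $1$-cocycle with values in the centralizer $(Q^\Lambda)_\varphi$.

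Put $d_g(\Theta)=\|\Theta(u_g)-u_g\|_\varphi$. Since the elements of $\mathcal G$ are isometric for $\|\cdot\|_\varphi$, we have
$$d_g(\Theta^{-1})=d_g(\Theta),\qquad d_g(\Theta\Theta')\le d_g(\Theta)+d_g(\Theta').\tag{3.3}$$

**Lemma 3.2.** *Let $H\in Q_\psi$ be self-adjoint with $\psi(H)=0$, and let $f$ be a Dirichlet function. The automorphism*
$$\theta_f=\bigotimes_{x\in\Lambda}\operatorname{Ad}e^{if(x)H}$$
*of $Q^\Lambda$ extends to an element of $\mathcal G$ with $d_g(\theta_f)\le\|H\|_\psi\,\|g\cdot f-f\|_2$ for all $g\in\Lambda$.*

*Proof.* Each $\operatorname{Ad}e^{itH}$ preserves $\psi$. So $\theta_\zeta$ is a well defined state preserving automorphism for every function $\zeta:\Lambda\to\mathbb R$. We have $\theta_\zeta\theta_{\zeta'}=\theta_{\zeta+\zeta'}$ and $\alpha_g\theta_\zeta\alpha_g^{-1}=\theta_{g\cdot\zeta}$.

For finitely supported $\zeta$, put $U(\zeta)=\exp\big(i\sum_x\zeta(x)H_x\big)\in(Q^\Lambda)_\varphi$. The $H_x$ commute and are pairwise orthogonal, so
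$$\|U(\zeta)-U(\zeta')\|_\varphi\le\Big\|\sum_x(\zeta(x)-\zeta'(x))H_x\Big\|_\varphi=\|H\|_\psi\,\|\zeta-\zeta'\|_2 .$$
The unitary group of the finite von Neumann algebra $(Q^\Lambda)_\varphi$ is complete in this norm. Hence $U$ extends to a continuous homomorphism on $\ell^2_{\mathbb R}(\Lambda)$ that satisfies the same Lipschitz bound. By continuity, $\alpha_g(U(\zeta))=U(g\cdot\zeta)$. Also $\operatorname{Ad}U(\zeta)=\theta_\zeta$, as one checks on each $Q^F$ with $F$ finite.

Put $w_g=U(f-g\cdot f)$. Then
$$w_g\,\alpha_g(w_h)=w_{gh},\qquad\theta_f\,\alpha_g\,\theta_f^{-1}=\theta_{f-g\cdot f}\,\alpha_g=\operatorname{Ad}w_g\circ\alpha_g .$$
So $\theta_f$ extends to the crossed product by $u_g\mapsto w_gu_g$, and $d_g(\theta_f)=\|w_g-1\|_\varphi$ satisfies the stated bound. ∎

## 4 An absorption theorem

In this section, $\Lambda$ is a countable group with $\beta_1^{(2)}(\Lambda)>0$ and $(P,\phi)$ is arbitrary. We fix a sequence $\gamma_1,\gamma_2,\dots$ of admissible numbers for $(P,\phi)$, with repetitions allowed. Put
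$$(B_n,\omega_n)=(M_2(\mathbb C),\omega_{\gamma_n}),\qquad(Q,\psi)=(P,\phi)\mathbin{\overline\otimes}\overline{\bigotimes_{n\ge1}}\,(B_n,\omega_n).$$
Let $Q_n=P\otimes B_1\otimes\dots\otimes B_n\subset Q$, so that $Q_0=P$. We keep the notations $\varphi$, $\mathcal G$ and $d_g$ of Section 3.

**Theorem 4.1.** *For every finite $K\subset\Lambda$ and $\varepsilon>0$, there exist a state preserving isomorphism $\Psi:P^\Lambda\to Q^\Lambda$ and a $1$-cocycle $v_g\in\mathcal U((Q^\Lambda)_\varphi)$ such that*
$$\Psi\circ\alpha_g=\operatorname{Ad}v_g\circ\alpha_g\circ\Psi\ \text{ for all }g\in\Lambda,\qquad\|v_g-1\|_\varphi\le\varepsilon\ \text{ for all }g\in K.$$

We first show how to hide finitely many copies of a single $B_n$.

**Lemma 4.2.** *Let $n\ge1$, let $F,K\subset\Lambda$ be finite and let $\varepsilon>0$. There exist $\Theta\in\mathcal G$ and a finite set $F'\supset F$ with the following properties.*

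1. *$\Theta$ is the identity on $Q_{n-1}^F$.*
2. *$d_g(\Theta)\le\varepsilon$ for all $g\in K$.*
3. *For every $y\in Q_n^F$, there is a $y'\in Q_{n-1}^{F'}$ with $\|y'\|\le\|y\|$ and $\|\Theta(y)-y'\|_\varphi\le\varepsilon\|y\|$.*

*Proof.* **Step 1: a partial flip.** Since $\gamma_n$ is admissible, there is a nonzero $*$-homomorphism $\iota:B_n\to P$ with $\iota(e_{12})\in P_{\phi,\gamma_n}$. It need not be unital, but it intertwines the modular groups. Put $p=\iota(1)\in P_\phi$ and
$$W=(1-p)\otimes1+\sum_{i,j=1}^2\iota(e_{ij})\otimes e_{ji}\ \in\ P\otimes B_n\subset Q.$$
Then $W$ is a self-adjoint unitary in $Q_\psi$, and
$$W(1\otimes b)W=\iota(b)\otimes1+(1-p)\otimes b\qquad(b\in B_n).\tag{4.1}$$
Let $T=(1-W)/2$ and $H=\pi(T-\psi(T)1)$. Since $T$ is a projection, $\operatorname{Ad}e^{iH}=\operatorname{Ad}W$. We apply Lemma 3.2 with this $H$.

For $h\in\Lambda$, let $\tau_h$ be the automorphism of $Q^\Lambda$ that maps $b_x$ to $b_{xh}$ for $b\in B_n$, and is the identity on $P^\Lambda$ and on $B_m^\Lambda$ for $m\ne n$. It commutes with $\alpha$. So it extends to an element of $\mathcal G$ fixing every $u_g$.

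**Step 2: repeating the flip.** The flip succeeds only under the projection $p$, so we try $k$ times. Choose $k\ge1$ with $|F|\,(1-\phi(p))^k\le\varepsilon^2$.

Put $F_0=F$. Suppose that $F_0,\dots,F_{j-1}$ have been defined, and write $E_{j-1}$ for their union. By Lemmas 3.1 and 3.2, there are $h_j\in\Lambda$ and a Dirichlet function $f_j$ such that $f_j=0$ on $E_{j-1}$, $f_j=1$ on $E_{j-1}h_j$, and
$$\Theta_j=\theta_{f_j}\circ\tau_{h_j}\quad\text{satisfies}\quad d_g(\Theta_j)\le\varepsilon/k\ \text{ for all }g\in K.$$
Put $F_j=F_{j-1}h_j$. Since $f_j=1$ on $F_j$, this set is disjoint from $E_{j-1}$. Also, $\Theta_j$ is the identity on $Q_{n-1}^{E_{j-1}}$.

Define $\Theta=\Theta_k\cdots\Theta_1$ and $F'=F_0\cup\dots\cup F_k$. Property 1 is clear, and property 2 follows from (3.3).

**Step 3: proof of property 3.** For $x\in F$, write $x_0=x$ and $x_j=xh_1\cdots h_j\in F_j$. The points $x_j$, with $x\in F$ and $0\le j\le k$, are all distinct. By (4.1),
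$$\Theta_j(b_{x_{j-1}})=\iota(b)_{x_j}+(1-p)_{x_j}\,b_{x_j}\qquad(b\in B_n).$$
Put $r_{x,0}=1$ and $r_{x,j}=(1-p)_{x_1}\cdots(1-p)_{x_j}$. Because $\Theta_j$ is the identity on $P^{E_{j-1}}$, induction on the number of factors gives
$$\Theta(b_x)=\sum_{j=1}^kr_{x,j-1}\,\iota(b)_{x_j}+r_{x,k}\,b_{x_k}.\tag{4.2}$$

Consider the projection
$$q=\prod_{x\in F}(1-r_{x,k})\in P^{F'\setminus F}.$$
It satisfies $\varphi(1-q)\le|F|\,(1-\phi(p))^k\le\varepsilon^2$. It commutes with $\Theta(Q_{n-1}^F)=Q_{n-1}^F$. Since $p$ commutes with $\iota(B_n)$ and with $B_n$, the projection $q$ also commutes with all the elements in (4.2). Moreover, $q$ annihilates the last term of (4.2), so $q\,\Theta(b_x)\in P^{F'}$.

The algebra $Q_n^F$ is algebraically generated by $Q_{n-1}^F$ and the elements $b_x$ with $b\in B_n$ and $x\in F$. It follows that $y\mapsto y'=q\,\Theta(y)$ is a $*$-homomorphism from $Q_n^F$ to $Q_{n-1}^{F'}$. Finally,
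$$\|\Theta(y)-y'\|_\varphi=\|\Theta(y)(1-q)\|_\varphi\le\|y\|\,\varphi(1-q)^{1/2}\le\varepsilon\|y\|.\qquad∎$$

**Lemma 4.3.** *Let $F,K\subset\Lambda$ and $Y\subset Q^\Lambda$ be finite, and let $\varepsilon>0$. There exist $\Theta\in\mathcal G$ and a finite set $F'\subset\Lambda$ such that $\Theta$ is the identity on $P^F$, $d_g(\Theta)\le\varepsilon$ for all $g\in K$, and $\operatorname{dist}(\Theta(y),P^{F'})<\varepsilon$ for all $y\in Y$.*

*Proof.* The union of the algebras $Q_n^E$, with $n\geq 1$ and $E\subset\Lambda$ finite, is $\|\cdot\|_\varphi$-dense in $Q^\Lambda$. The elements of $\mathcal G$ are isometric. After approximating $Y$ and enlarging $F$, we may therefore assume that $Y\subset Q_n^F$.

Apply Lemma 4.2 successively at the levels $n,n-1,\dots,1$, with a tolerance $\delta>0$. At each level, use the set $F'$ from the preceding level as the new $F$. The composition $\Theta$ of the $n$ automorphisms is the identity on $P^F$ and satisfies $d_g(\Theta)\le n\delta$ for $g\in K$. With $F'$ the last of the finite sets, $\operatorname{dist}(\Theta(y),P^{F'})\le n\delta\|y\|$ for all $y\in Y$. It remains to take $\delta$ small enough. ∎

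*Proof of Theorem 4.1.* Fix a $\|\cdot\|_\varphi$-dense sequence $(y_i)$ in $Q^\Lambda$. We construct automorphisms $\Theta_m\in\mathcal G$ and finite sets $K=F_1\subset F_2\subset\cdots$ with union $\Lambda$. Writing $\Psi_0=\mathrm{id}$ and $\Psi_m=\Theta_1^{-1}\cdots\Theta_m^{-1}$, we require the following.

- (a) $\Theta_m$ is the identity on $P^{F_m}$.
- (b) $d_g(\Theta_m)\le2^{-m}\varepsilon$ for all $g\in F_m$.
- (c) $\operatorname{dist}(\Psi_m^{-1}(y_i),P^{F_{m+1}})<1/m$ for all $i\le m$.

Given $F_m$ and $\Psi_{m-1}$, apply Lemma 4.3 to $Y=\{\Psi_{m-1}^{-1}(y_i)\mid i\le m\}$. This gives $\Theta_m$ and a finite set $F'$. Let $F_{m+1}$ contain $F_m$, $F'$ and the $m$-th element of an enumeration of $\Lambda$. Since $\Psi_m^{-1}=\Theta_m\Psi_{m-1}^{-1}$, conditions (a)–(c) hold.

*The isomorphism.* By (a), the maps $\Psi_l$ with $l\ge m$ all agree on $P^{F_{m+1}}$. So they define a state preserving $*$-homomorphism $\Psi$ from $\mathcal A=\bigcup_mP^{F_m}$ to $Q^\Lambda$ that intertwines the modular groups. By (c), the image of $\Psi$ is $\|\cdot\|_\varphi$-dense.

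Hence $\Psi$ induces a unitary $L^2(P^\Lambda)\to L^2(Q^\Lambda)$. Conjugation by this unitary extends $\Psi$ to a state preserving isomorphism of $P^\Lambda$ onto $N=\Psi(\mathcal A)''\subset Q^\Lambda$. The algebra $N$ is globally invariant under the modular group. By Takesaki's theorem [Ta72], there is a state preserving conditional expectation of $Q^\Lambda$ onto $N$. Since $L^2(N)=L^2(Q^\Lambda)$, this expectation is the identity, and $N=Q^\Lambda$.

*The cocycle.* Write $\Psi_m(u_g)=v_g^{(m)}u_g$. By (3.3),
$$\|v_g^{(m)}-v_g^{(m-1)}\|_\varphi=\|\Theta_m^{-1}(u_g)-u_g\|_\varphi=d_g(\Theta_m).$$
By (b), this is summable for every $g$. So the $1$-cocycles $v^{(m)}$ converge pointwise to a $1$-cocycle $v$ with values in $\mathcal U((Q^\Lambda)_\varphi)$. For $g\in K$, we have $\|v_g-1\|_\varphi\le\sum_m2^{-m}\varepsilon=\varepsilon$.

Let $a\in\mathcal A$ and $g\in\Lambda$. For every $m$,
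$$\Psi_m(\alpha_g(a))=v_g^{(m)}\,\alpha_g(\Psi_m(a))\,(v_g^{(m)})^*.$$
For large $m$, we have $\Psi_m(a)=\Psi(a)$ and $\Psi_m(\alpha_g(a))=\Psi(\alpha_g(a))$. Letting $m\to\infty$ gives $\Psi\circ\alpha_g=\operatorname{Ad}v_g\circ\alpha_g\circ\Psi$ on $\mathcal A$, and hence on $P^\Lambda$. ∎

## 5 Proofs of Theorems A, B and C

*Proof of Theorem B.* Assume that $P_{\rm ap}$ is nonabelian. By Lemma 2.1, the countable set $S$ of admissible numbers is nonempty and generates $\Gamma$. Apply Theorem 4.1 to a sequence that lists each element of $S$ infinitely often. This gives $P^\Lambda\sim(P\mathbin{\overline\otimes}R_S)^\Lambda$. By Lemma 2.2, $(R_S,\omega_S)\cong(R_\Gamma,\omega_\Gamma)$. A state preserving isomorphism of bases induces a conjugacy of the Bernoulli actions, so $P^\Lambda\sim(P\mathbin{\overline\otimes}R_\Gamma)^\Lambda$.

Now assume that $P_{\rm ap}$ is abelian. By Lemma 2.1, $\Gamma=\{1\}$ and $P_{\rm ap}=P_\phi$. The unitary group $(\Delta_\phi^{it})$ has no eigenvectors in $L^2(P)\ominus L^2(P_\phi)$. The tensor product of this part with any unitary representation of $\mathbb R$ then has no eigenvectors either. So the centralizer of $\phi^\Lambda$ is the abelian algebra $(P_\phi)^\Lambda$. The centralizer of $(\phi\otimes\omega_\Gamma)^\Lambda$ contains $R$, so no state preserving isomorphism exists. ∎

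*Proof of Theorem C.* Write $\Gamma_i=\Gamma(P_i,\phi_i)$. By Theorem B and Lemma 2.2,
$$P_i^\Lambda\ \sim\ (P_i\mathbin{\overline\otimes}R_{\Gamma_i})^\Lambda\ \sim\ \mathcal Z(P_i)^\Lambda\mathbin{\overline\otimes}R_{\Gamma_i}^\Lambda ,$$
where $\Lambda$ acts diagonally on the right hand side. So the two conditions are sufficient.

Conversely, the modular point spectrum of $\phi_i^\Lambda$ equals $\Gamma_i$, and it is preserved by state preserving isomorphisms. Inner automorphisms act trivially on the center. Therefore, a state preserving cocycle conjugacy restricts to a conjugacy between the actions on $\mathcal Z(P_i^\Lambda)=\mathcal Z(P_i)^\Lambda$. ∎

*Proof of Theorem A.* A nontrivial factor is nonabelian and has trivial center. So 1 ⇒ 2 is a special case of Theorem C. The implication 2 ⇒ 3 was noted in Section 2.2. Since $\Lambda$ is nonamenable, $(P_i,\phi_i)^\Lambda\rtimes\Lambda$ is a full factor whose Sd-invariant is $\Gamma(P_i,\phi_i)$, see [Co74] and [VV15, Section 1 and Lemma 2.7]. This gives 3 ⇒ 1.

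For the last statement, let $\Lambda_0,\Lambda_1$ be icc groups in $\mathcal C$. By [VV15, Theorem 6.1], an isomorphism $(P_0,\phi_0)^{\Lambda_0}\rtimes\Lambda_0\cong(P_1,\phi_1)^{\Lambda_1}\rtimes\Lambda_1$ forces $\Lambda_0\cong\Lambda_1$ and $\Gamma(P_0,\phi_0)=\Gamma(P_1,\phi_1)$. When $\beta_1^{(2)}(\Lambda_i)>0$, the converse is the implication 1 ⇒ 3. ∎

## Appendix: Hilbert–Schmidt perturbations of the regular representation

We prove Theorem D. The Hilbert–Schmidt norm is denoted by $\|\cdot\|_{\rm HS}$.

*Sufficiency.* Assume that $\beta_1^{(2)}(\Lambda)>0$. By transitivity, it suffices to treat $k=1$. Let $\pi=\lambda^{(l)}$ act on the Hilbert space $\mathcal H$ with orthonormal basis $\delta_x^j$, where $x\in\Lambda$ and $0\le j<l$. We view $\ell^2(\Lambda)\subset\mathcal H$ as the copy with $j=0$.

Let $\mathcal V$ be the group of unitaries $V$ on $\mathcal H$ for which $d_g(V)=\|V\pi_gV^*-\pi_g\|_{\rm HS}$ is finite for all $g$. The relations (3.3) hold for these $d_g$.

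Fix $1\le n<l$. For a Dirichlet function $f$, let $V_f$ rotate each plane spanned by $\delta_x^n$ and $\delta_x^0$ through the angle $\frac\pi2f(x)$, from $\delta_x^n$ towards $\delta_x^0$. Let it fix the other basis vectors. Then
$$d_g(V_f)=\|V_f-V_{g\cdot f}\|_{\rm HS}\le3\,\|f-g\cdot f\|_2 .$$
Given a finite set $F$, take $f$ and $h$ from Lemma 3.1, and precompose $V_f$ with the right translation of the $n$-th copy by $h$. The resulting element of $\mathcal V$ fixes $\delta_x^j$ for $x\in F$ and $j\ne n$, and maps $\delta_x^n$ to $\delta^0_{xh}$ for $x\in F$. Its $d_g$ can be made arbitrarily small on any given finite set of $g$.

We can compose such unitaries for successive values of $n$, enlarging $F$ each time. This gives the analogue of Lemma 4.3: any finite subset of $\mathcal H$ can be moved arbitrarily close to $\ell^2(\Lambda)$ by an element of $\mathcal V$ that is the identity on $\ell^2(F)$ and has $d_g$ arbitrarily small on a given finite set.

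Fix a dense sequence $(\eta_i)$ in $\mathcal H$. As in the proof of Theorem 4.1, we obtain $V_m\in\mathcal V$ and finite sets $F_m$ increasing to $\Lambda$ such that, with $T_m=V_1^*\cdots V_m^*$:

- (a) $V_m$ is the identity on $\ell^2(F_m)$;
- (b) $d_g(V_m)\le2^{-m}$ for all $g\in F_m$;
- (c) $\operatorname{dist}(T_m^*\eta_i,\ell^2(F_{m+1}))<1/m$ for all $i\le m$.

By (a) and (c), the restrictions of $T_m$ to $\ell^2(\Lambda)$ converge strongly to a unitary $U:\ell^2(\Lambda)\to\mathcal H$. By (b), the operators $T_m\pi_gT_m^*-\pi_g$ converge in Hilbert–Schmidt norm to some $D_g$. Passing to the limit in $T_m\pi_g\xi=(T_m\pi_gT_m^*)T_m\xi$, for $\xi\in\ell^2(\Lambda)$, gives $U\lambda_gU^*=\pi_g+D_g$.

*Necessity.* Assume that $\beta_1^{(2)}(\Lambda)=0$ and that $U$ exists. Write $g\cdot T=\lambda_g^{(l)}T(\lambda_g^{(k)})^*$. Then $c(g)=g\cdot U-U$ is a $1$-cocycle with values in the Hilbert–Schmidt operators. By Fell's absorption principle, this representation is a multiple of $\lambda$.

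Since $H^1(\Lambda,\ell^2(\Lambda))=0$, each component of $c$ is the coboundary of a vector $\xi_j\in\ell^2(\Lambda)$. By (3.1),
$$\sum_j\|\xi_j\|_2^2\le\kappa\sum_{g\in K_0}\|c(g)\|_{\rm HS}^2<\infty .$$
Thus $c(g)=g\cdot T-T$ for a Hilbert–Schmidt operator $T$, and $V=U-T$ intertwines $\lambda^{(k)}$ and $\lambda^{(l)}$.

The self-adjoint compact operators $V^*V-1$ and $VV^*-1$ commute with multiples of $\lambda$. These representations have no nonzero finite dimensional subrepresentations, so both operators vanish. Hence $\lambda^{(k)}$ and $\lambda^{(l)}$ are unitarily equivalent. Comparing Murray–von Neumann dimensions gives $k=l$, a contradiction. ∎
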